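\documentclass{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\def\RR{\mathbb{R}}
\def\Re{\operatorname{Re}}
\def\Div{\operatorname{div}}
\def\sech{\operatorname{sech}}
\def\HH{\mathcal{H}}
\def\DD{\mathcal{D}}
\def\bu{\mathbf{u}}
\def\bw{\mathbf{w}}
\def\myqed{\hfill$\square$\bigskip}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\title{Multidimensional stability and instability of undercompressive liquid--vapor fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the stability, in every dimension $d\ge2$, of the large-amplitude undercompressive profiles that describe slow phase change in a van der Waals fluid with viscosity and capillarity. No spectral hypothesis is made. Condensation fronts are nonlinearly asymptotically stable under small Sobolev perturbations. Evaporation fronts are spectrally stable in one dimension but nonlinearly unstable in two or more, with unstable wave numbers and growth rates given by Landau's dispersion relation. For the near-equilibrium phase-transition fronts of the Navier--Stokes--Korteweg system, this answers the question of multidimensional stability raised by Howard and Zumbrun. The main step is a reduction of the resolvent equation to one scalar equation, valid uniformly across the acoustic, capillary, viscous and convective regimes.
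\end{abstract}

\section{Introduction}\label{intro}

In \cite{HZ}, Howard and Zumbrun proved that an Evans function condition implies one-dimensional nonlinear stability for shock profiles of strictly parabolic systems, including undercompressive ones. Real viscosity was treated later in \cite{RZ}. Their main application, by way of the spectral analysis in \cite{Z1}, was to phase-transition profiles near equilibrium in Slemrod's viscosity--capillarity model \cite{Sl}. They left the physical dimensions open, for two reasons \cite[Remarks 3 and 4]{HZ}. The general theory of \cite{Z2} reached undercompressive shocks only for $d\ge4$, and the change of variables that turns a capillary fluid into a strictly parabolic system works only for $d=1$. There is also a third obstacle, which is to verify the multidimensional spectral condition for a profile of large amplitude.

Here we solve the problem for the isothermal Navier--Stokes--Korteweg system near equilibrium. The answer depends on the direction of the phase change, a distinction that is invisible in one dimension: \emph{condensation fronts are stable and evaporation fronts are unstable}. We know of no earlier unconditional proof of long-time nonlinear stability, in the whole space $\RR^d$ with $d\ge 2$, for an undercompressive profile of a fluid system.

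The closest earlier work concerns sharp interfaces. Benzoni-Gavage \cite{BG1,BG2} showed that dissipationless subsonic phase boundaries are weakly stable, and that they satisfy the uniform Lopatinski condition when a small viscosity enters the kinetic relation. Coulombel \cite{C} and Wang and Xin \cite{WX} obtained the corresponding local existence results. Almost static phase boundaries in elastic solids were studied in \cite{FP}. The small-viscosity limit for multidimensional undercompressive shocks was justified in \cite{GMWZ1}, on bounded time intervals and under an Evans function hypothesis. Recent stability results such as \cite{HX} and \cite{GKT} concern, respectively, compressive shocks and Korteweg equilibria. In physics, the instability of a front across which a fluid expands goes back to Darrieus and Landau \cite{L}. The contrast between evaporation and condensation was found formally, for a model of the interstellar medium, in \cite{IIK}.

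\medbreak
We write points of $\RR^d$, $d\ge2$, as $(x,y)\in\RR\times\RR^{d-1}$, and consider
\begin{equation}\label{nsk}
\begin{aligned}
&\partial_t\rho+\Div(\rho\bu)=0,\\
&\partial_t(\rho\bu)+\Div(\rho\bu\otimes\bu)+\nabla p(\rho)=\mathcal A\bu+\kappa\rho\nabla\Delta\rho,
\end{aligned}
\end{equation}
where $\mathcal A\bu=\mu\Delta\bu+(\nu-\mu)\nabla\Div\bu$. Our assumptions are as follows.

\medskip
(H0)\quad $\mu,\nu,\kappa$ are positive constants, and $p$ is smooth on an open interval $I\subset(0,\infty)$.

\medskip
(H1)\quad There are $\rho_v<\rho_l$ in $I$ and a function $W$ with $\rho W''=p'$, such that $W>0$ on $(\rho_v,\rho_l)$, while $W=W'=0$ and $W''>0$ at $\rho_v$ and $\rho_l$.

\medskip
\noindent Thus $\rho_v,\rho_l$ are the Maxwell densities of vapor and liquid. The van der Waals law satisfies (H1) at every subcritical temperature. After rescaling $(t,x,y)$ and adding a constant to $p$, we take $\kappa=1$ and $p=\rho W'-W$.

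By Galilean invariance and reflection, it suffices to study standing profiles $(\bar\rho(x),\bar u(x)e_1)$ with mass flux $m=\bar\rho\bar u\ge0$. They solve
\begin{equation}\label{profile}
p(\bar\rho)+\frac{m^2}{\bar\rho}+\nu m\frac{\bar\rho'}{\bar\rho^2}-\bar\rho\bar\rho''+\frac12(\bar\rho')^2=p_*
\end{equation}
for some constant $p_*$. For $m=p_*=0$ there are two monotone connections $\rho_0$ between the Maxwell states, one increasing and one decreasing, with $(\rho_0')^2=2W(\rho_0)$ and $\rho_0(0)=(\rho_v+\rho_l)/2$. It is well known that they persist for small $m$; compare \cite{Sl,BG2}.

\begin{lemma}[Profiles]\label{profiles}
For either choice of $\rho_0$ and all small $m\ge0$, \eqref{profile} has a locally unique solution $(\bar\rho,p_*)$ near $(\rho_0,0)$ with $\bar\rho(0)=\rho_0(0)$. It has limits $\rho_\pm$ at $\pm\infty$, and for all $j\ge0$
$$
|\partial_x^j(\bar\rho-\rho_0)|\le C_jm,\qquad |\partial_x^j(\bar\rho-\rho_\pm)|\le C_je^{-\theta_0|x|}\quad(\pm x\ge0),
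$$
with $C_j$ and $\theta_0>0$ independent of $m$, and $\theta_0^2\le W''(\rho_\pm)$.
\end{lemma}

\begin{definition}
For $m>0$ the profile is a {\it condensation profile} if $\rho_0$ is increasing, so that fluid enters as vapor and leaves as liquid. Otherwise it is an {\it evaporation profile}.
\end{definition}

Both end states are subsonic. Hence there are $d+1$ incoming characteristics for $d+1$ equations, and the profiles are undercompressive. Their amplitude does not tend to zero with $m$. Set
$$
R=\rho_-+\rho_+,\qquad a=\frac1{\rho_-}-\frac1{\rho_+},\qquad \sigma=\int_\RR(\bar\rho')^2dx,
$$
and let $R_0,a_0,\sigma_0$ be the values at $m=0$; the differences are $O(m)$. The number $\sigma_0$ is the surface tension. We have $a_0>0$ for condensation and $a_0<0$ for evaporation.

Perturbations of density and velocity are measured in $\HH^j=H^{j+1}\times H^j$, with norm $\|\cdot\|_j$. Fix an integer $s>d/2+2$.

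\begin{theorem}[Condensation]\label{stable}
Assume (H0)--(H1). For each sufficiently small $m>0$, the condensation profile is nonlinearly asymptotically stable in the following sense. If
$$
E_0:=\|(\rho,\bu)|_{t=0}-(\bar\rho,\bar ue_1)\|_s
$$
is sufficiently small, then \eqref{nsk} has a unique global solution whose difference from the profile lies in $C([0,\infty);\HH^s)\cap L^2_{\rm loc}([0,\infty);\HH^{s+1})$. There is a function $\psi(t,y)$, with $\psi(0,\cdot)=0$, such that
$$
\mathcal V(t,x,y):=(\rho,\bu)(t,x-\psi(t,y),y)-(\bar\rho,\bar ue_1)(x)
$$
satisfies
\begin{equation}\label{mainest}
\sup_{t\ge0}\big(\|\mathcal V\|_s^2+\|\nabla_{t,y}\psi\|_{L^2}^2\big)+\int_0^\infty\big(\|\nabla\mathcal V\|_s^2+\|\nabla_{t,y}\psi\|_{L^2}^2\big)dt\le CE_0^2,
\end{equation}
and $\|\mathcal V(t)\|_s+\|\nabla_{t,y}\psi(t)\|_{L^2}\to0$ as $t\to\infty$. The constant $C$ and the threshold for $E_0$ depend on $m$.

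If $d\ge3$, or if $d=2$ and $(1+|y|)\mathcal V(0)\in\HH^1$, then also $\|\psi(t)\|_{L^\infty}\to0$. The solution then converges uniformly to the unshifted profile.
\end{theorem}

Let $L_\xi$ be the linearization about the profile, acting on perturbations with transverse frequency $\xi\in\RR^{d-1}$.

\begin{theorem}[Evaporation]\label{unstable}
Assume (H0)--(H1), let $0<\delta<1/2$, and put $k_c=|a_0|m^2/\sigma_0$. For each sufficiently small $m>0$, the evaporation profile has the following properties.

(i) If $\xi=0$ or $|\xi|\ge(1+\delta)k_c$, then $L_\xi$ has no spectrum in $\Re\lambda>0$.

(ii) If $\delta k_c\le|\xi|\le(1-\delta)k_c$, then $L_\xi$ has a positive eigenvalue $\lambda=m|\xi|(\Lambda+O(m^{1/2}))$, where $\Lambda$ is the positive root of
\begin{equation}\label{landau}
R_0\Lambda^2+2\Lambda+a_0+\sigma_0|\xi|/m^2=0.
\end{equation}

(iii) There are $c_*>0$ and a sequence of smooth initial perturbations, tending to zero in every $\HH^j$, for each of which the solution exists up to a time $T$ at which
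$$
\|\nabla_y(\rho,\bu)(T)\|_{L^2}\ge c_*.
$$
\end{theorem}

\begin{remark}
The quantity $\|\nabla_y(\rho,\bu)\|_{L^2}$ measures departure from planarity and does not refer to any choice of shift. Under Theorem \ref{stable} it stays $O(E_0)$ and tends to zero. The two theorems therefore give opposite answers to the same question.
\end{remark}

\begin{remark}
Equation \eqref{landau} is Landau's relation \cite{L} for a front with surface tension and prescribed mass flux. The flux is not prescribed in \eqref{nsk}. However, viscosity inside the layer resists changes of flux, and this effect dominates as $m\to0$. There is no conflict with \cite{BG2}, where the viscosity is small at fixed mass flux. We take the limits in the opposite order.
\end{remark}

\begin{remark}
The stability half is the delicate one. The static interface carries capillary waves with $|\lambda|\sim|\xi|^{3/2}$, whose damping relative to their frequency vanishes as $\xi\to0$. Convection competes with capillarity at $|\xi|\sim m^2$, and with viscosity at $|\lambda|\sim m^2$. Lemma \ref{reduction} covers these scales at once, with a relative error $\varepsilon$. Lemma \ref{dispersion} bounds the reduced symbol from below by the larger relative amount $\varepsilon^{1/2}$. The derivation is a rigorous form of the inner--outer matching used formally in flame theory \cite{MM}.

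For the nonlinear step we combine shock tracking, as in \cite{G,HZ}, with a space-time $L^2$ estimate near the front. That estimate uses an auxiliary absorbing problem, in the spirit of the comparison with dissipative boundary conditions in \cite{GMWZ2}.
\end{remark}

\begin{remark}
We do not treat large mass flux, heat conduction, or rates of decay. Nor do we address the scalar diffusive--dispersive problem also mentioned in \cite{HZ}.
\end{remark}

{\bf Plan of the paper.} Section \ref{lin} states the spectral lemmas and deduces the linearized estimates from them. Theorem \ref{stable} is proved in Section \ref{cond} and Theorem \ref{unstable} in Section \ref{evap}. All the lemmas are proved in Section \ref{tech}.

\section{Linearized estimates}\label{lin}

From now on we drop the bars, so that $\rho(x)$ and $u(x)=m/\rho(x)$ denote the profile. Let $U$ be the pair of conserved variables (density and momentum), and let $\bar U=(\rho,me_1)$. We write perturbations as
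$$
U=\bar U+\mathsf TV,\qquad V=(r,\bw),\qquad \mathsf TV=(r,\rho\bw+ure_1).
$$
The linearized equation $\partial_tV=LV$ reads
\begin{equation}\label{linear}
\begin{aligned}
&\partial_tr+\Div(\rho\bw+ure_1)=0,\\
&\rho\partial_t\bw+m\partial_x\bw+\Big(\rho u'w_1+\frac{\nu u''}{\rho}r\Big)e_1+\rho\nabla\big(W''(\rho)r-\Delta r\big)=\mathcal A\bw.
\end{aligned}
\end{equation}
Let $L_\pm$ be the constant-coefficient limits of $L$. The translation mode $\Phi=(\rho',u'e_1)$ satisfies $L\Phi=0$. Define
$$
\ell(V)=\frac{\int r\rho_0'\,dx}{\int\rho'\rho_0'\,dx},\qquad \omega(x)=\sech(\theta x),\qquad \theta=\theta_0/4,
$$
so that $\ell(\Phi)=1$. After Fourier transformation in $y$ we put $k=|\xi|$, and the norms $\|\cdot\|_j$ are formed with $(1+k^2-\partial_x^2)^{1/2}$. Time integrals are over $(0,\infty)$ unless we say otherwise.

The principal part of $L$ is
$$
\mathcal P(r,\bw)=\big(-\rho\Div\bw,\ \nabla\Delta r+\rho^{-1}\mathcal A\bw\big),
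$$
which maps $\HH^{j+2}$ to $\HH^j$. A differential operator is of {\it lower order} if it maps $\HH^{j+1}$ to $\HH^j$ and its coefficients are functions of $x$ with bounded derivatives of all orders.

\begin{lemma}[Parabolic estimate]\label{parabolic}
Let $\tilde L$ be $\mathcal P$ plus a lower-order operator, where $\rho$ may also be replaced by $\rho_\pm$. For integers $j\ge0$, the problem $\partial_tV=\tilde LV+g$ is well posed in $\HH^j$, and on any interval $(0,T)$
$$
\|V\|_{L^\infty\HH^j}+\|V\|_{L^2\HH^{j+1}}\le C\big(\|V(0)\|_j+\|g\|_{L^2\HH^{j-1}}+\|V\|_{L^2L^2}\big),
$$
with $C$ independent of $T$.
\end{lemma}

For integers $j\ge1$ define
\begin{align*}
\|V\|_{X^j}&=\|V\|_{L^\infty\HH^j}+\|\nabla V\|_{L^2\HH^j}+\|\omega V\|_{L^2\HH^{j+1}},\\
\|g\|_{Y^j}&=\inf\big\{\|Q\|_{L^2\HH^j}+\|\omega^{-1}f\|_{L^2\HH^{j-1}}:\ g=\Div Q+f\big\}.
\end{align*}

\begin{lemma}[Absorbing problem]\label{absorbing}
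If $\partial_tV=(L_\pm-\omega^2)V+g$, then $\|V\|_{X^j}\le C(\|V(0)\|_j+\|g\|_{Y^j})$.
\end{lemma}

The next three lemmas hold for both kinds of profile. They use the notation
\begin{equation}\label{scales}
\begin{gathered}
h=|\lambda|+k,\qquad n=|\lambda|+mk,\qquad \tau=m+|\lambda|^{1/2}+k,\\
M=n^2+k^3,\qquad \varepsilon=n/k+\tau.
\end{gathered}
\end{equation}

\begin{lemma}[Frequencies away from zero]\label{away}
For $\Re\lambda>0$, the operator $\lambda-L_\xi:\HH^2\to\HH^0$ is Fredholm of index zero. Given $h_0>0$, for all small $m$ it is invertible when $h\ge h_0$, and
$$
|\lambda|\|Z\|_0+\|Z\|_2\le C\|(\lambda-L_\xi)Z\|_0.
$$
\end{lemma}

At low frequencies the problem is governed by the function
\begin{equation}\label{D}
\DD(\lambda,k)=R\lambda^2+k\Gamma\,(2\lambda+mak)+\sigma k^3,
\end{equation}
where, with the principal square root,
$$
\Gamma=\frac{S_+S_-+m^2}{S_++S_-},\qquad S_\pm=\sqrt{m^2+4\mu\rho_\pm\lambda+4\mu^2k^2}+2\mu k.
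$$
The parameter $\alpha$ in the next lemma is needed only for Theorem \ref{unstable}(ii).

\begin{lemma}[Low-frequency reduction]\label{reduction}
There are $\eta_0,C>0$ with the following property. Let $0<\eta\le\eta_0$, and let $m>0$ and $h$ be sufficiently small depending on $\eta$, with $\Re\lambda>0$. Suppose that $Z=V+\psi\Phi\in\HH^2$, where $\psi=\ell(Z)$, and that
\begin{equation}\label{bordered}
(\lambda-L_\xi)Z=f+\alpha\big(0,\rho^{-1}(\rho')^2e_1\big),\qquad \alpha\in\mathbb C,
\end{equation}
with $F:=\|\omega^{-1}f\|_0<\infty$.

(i) If $n\ge\eta k$ and $\alpha=0$, then $h|\psi|+\|\omega V\|_{L^2}\le C_mF$.

(ii) If $n\le\eta k$, then $\|\omega V\|_{L^2}\le C_m(k|\psi|+|\alpha|+F)$ and
\begin{equation}\label{reduced}
|\DD\psi+\sigma k\alpha|\le C\varepsilon\big(M|\psi|+k|\alpha|\big)+C_mkF.
\end{equation}
Here $C_m$ may depend on $m$ and $\eta$, but not on $(\lambda,\xi)$.
\end{lemma}

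\begin{lemma}[The reduced symbol]\label{dispersion}
Let $\Re\lambda>0$, $k>0$, and let $\varepsilon$ be small. With $\DD_0=R\lambda^2+2mk\lambda+am^2k^2+\sigma k^3$, we have
\begin{equation}\label{DD0}
|\DD-\DD_0|\le Ck^{1/4}M.
\end{equation}
For each $c_0>0$ there are $c,\varepsilon_0>0$ such that
\begin{equation}\label{lower}
|\DD|\ge c\,\varepsilon^{1/2}M\qquad\text{if }\varepsilon\le\varepsilon_0\text{ and }a_0+\sigma_0k/m^2\ge c_0.
\end{equation}
\end{lemma}

\begin{proposition}\label{resolvent}
For a condensation profile with small $m>0$, the operator $\lambda-L_\xi$ is invertible for all $\xi$ and all $\Re\lambda>0$. If $Z=(\lambda-L_\xi)^{-1}f$ and $\varphi=1_{\{k\le1\}}\ell(Z)$, then
\begin{equation}\label{local}
h|\varphi|+\|\omega(Z-\varphi\Phi)\|_{L^2}\le C_m\|\omega^{-1}f\|_0.
\end{equation}
\end{proposition}

{\bf Proof.} Since $a_0>0$, we may take $c_0=a_0$ in \eqref{lower}. Fix $\eta$ so that $2\eta\le\varepsilon_0$ and $C(2\eta)^{1/2}\le c/2$, with $C$ as in \eqref{reduced}. Then take $m$ and $h_0\le 1$ so small that, for $h\le h_0$, Lemma \ref{reduction} applies and $\tau\le\eta$.

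For $h\le h_0$ and $n\ge\eta k$, \eqref{local} is Lemma \ref{reduction}(i). For $h\le h_0$ and $n\le\eta k$, \eqref{reduced} and \eqref{lower} give $\varepsilon^{1/2}M|\varphi|\le C_mkF$. As $\varepsilon\ge m$ and $M\ge m^2k^2$, this yields $k|\varphi|\le C_mF$, and \eqref{local} follows. These bounds show that $\lambda-L_\xi$ is injective, hence invertible. For $h\ge h_0$, decrease $m$ further and apply Lemma \ref{away}.
\myqed

In the rest of this section and in Sections \ref{cond} and \ref{evap}, constants may depend on $m$. Let $\Pi$ be the Fourier projection onto $\{|\xi|\le1\}$, and set
$$
\|(V,\psi)\|_{\mathcal X^j}=\|V\|_{X^j}+\|\nabla_{t,y}\psi\|_{L^2L^2}+\|\nabla_{t,y}\psi\|_{L^\infty L^2}.
$$

\begin{proposition}\label{evolution}
For a condensation profile with small $m>0$, and for $j\ge1$, the problem
\begin{equation}\label{tracked}
(\partial_t-L)(V+\psi\Phi)=g,\qquad \partial_t\psi=\Pi\ell(V),\qquad (V,\psi)|_{t=0}=(V_0,0)
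\end{equation}
has a unique solution, and $\|(V,\psi)\|_{\mathcal X^j}\le C(\|V_0\|_j+\|g\|_{Y^j})$.
\end{proposition}

{\bf Proof.} Write $B=\|V_0\|_j+\|g\|_{Y^j}$. The problem is equivalent to
$$
(\partial_t-L)Z=g,\qquad (\partial_t+1)\psi=\Pi\ell(Z),\qquad V=Z-\psi\Phi,
$$
with $Z(0)=V_0$ and $\psi(0)=0$. This gives existence and uniqueness.

{\it Localizing the source.} Let $Z^\pm$ solve the absorbing problems of Lemma \ref{absorbing} with data $V_0$ and source $g$. Let $\chi_++\chi_-=1$ be a smooth partition of unity with $\chi_\pm$ supported in $\pm x\ge-1$. Put $Z^\sharp=\sum\chi_\pm Z^\pm$ and $Z^\flat=Z-Z^\sharp$. Then $Z^\flat(0)=0$ and
$$
(\partial_t-L)Z^\flat=g^\flat:=\sum_\pm(L\chi_\pm-\chi_\pm L_\pm+\omega^2\chi_\pm)Z^\pm.
$$
The coefficients on the right, and their derivatives, are $O(\omega^2)$. Hence $\|\omega^{-1}g^\flat\|_{L^2\HH^0}\le CB$ by Lemma \ref{absorbing}. Split $\psi=\psi^\sharp+\psi^\flat$ correspondingly. Since $\ell(Z^\sharp)$ is $O(B)$ in $L^2L^2$, so are $\psi^\sharp$ and $\nabla_{t,y}\psi^\sharp$.

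{\it Estimate near the front.} For each $\gamma>0$, the resolvent is analytic in $\lambda$ and bounded on $\Re\lambda\ge\gamma$, uniformly in $\xi$. This follows from Proposition \ref{resolvent}, Lemma \ref{away} and compactness. By the Paley--Wiener theorem we may take the Laplace--Fourier transform of $Z^\flat$ on $\Re\lambda=\gamma$. The transform of $\psi^\flat$ is $\varphi/(1+\lambda)$, and that of $Z^\flat-\psi^\flat\Phi$ is
$$
(\hat Z^\flat-\varphi\Phi)+\frac{\lambda\varphi}{1+\lambda}\Phi.
$$
Apply \eqref{local} and Plancherel's theorem, let $\gamma\to0$, and add the $\sharp$ parts. We obtain
$$
\|\nabla_{t,y}\psi\|_{L^2L^2}+\|\omega V\|_{L^2L^2}\le CB.
$$

{\it Global estimate.} Because $L\Phi=0$, the term $(\partial_t-L)(\psi\Phi)$ consists of derivatives of $\psi$ multiplied by exponentially decaying functions of $x$. As $\psi=\Pi\psi$, its $Y^j$ norm is $O(B)$. Lemma \ref{parabolic}, applied to $\omega V$ and $\tilde L=\omega L\omega^{-1}$, now gives $\|\omega V\|_{L^2\HH^{j+1}}\le CB$. Consequently $\chi_\pm V$ solves the absorbing problem with a source that is $O(B)$ in $Y^j$. Lemma \ref{absorbing} gives $\|V\|_{X^j}\le CB$.

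Finally, $\partial_t\psi=\Pi\ell(V)$ is $O(B)$ in $L^\infty L^2$. The same holds for $\nabla_y\psi$, since it vanishes at $t=0$, and it and its time derivative are $O(B)$ in $L^2L^2$.
\myqed

\section{Stability of condensation profiles}\label{cond}

The capillary force in \eqref{nsk} is the divergence of
$$
\big(\rho\Delta\rho+\tfrac12|\nabla\rho|^2\big)I-\nabla\rho\otimes\nabla\rho,
$$
where for this formula only $\rho$ is the full density. So \eqref{nsk} has the form $\partial_tU+\sum_i\partial_i\mathcal F^i=0$. We look for a solution with
$$
U(t,x-\psi(t,y),y)=\bar U(x)+\mathsf TV(t,x,y)=:U^\psi.
$$
The change of coordinates replaces $\partial_i$ by $\partial_i+(\partial_i\psi)\partial_x$ for $i\ge2$, and it preserves divergence form:
$$
\partial_tU^\psi+\partial_x\Big(\psi_tU^\psi+\mathcal F^1+\sum_{i\ge2}(\partial_i\psi)\mathcal F^i\Big)+\sum_{i\ge2}\partial_i\mathcal F^i=0.
$$
The first variation of $U$ is $\mathsf T(V+\psi\Phi)$. Expanding the fluxes therefore gives
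\begin{equation}\label{nonlinear}
(\partial_t-L)(V+\psi\Phi)=\mathcal N(V,\psi):=\mathsf T^{-1}\Div Q(V,\psi).
\end{equation}

We record the structure of $Q$. Put $\mathbf v=(r,\nabla r,\bw)$. By a {\it $\psi$-factor} we mean $\psi_t$ or a derivative of $\psi$ in $y$ of positive order. The momentum components of $Q$ are finite sums of terms
$$
G(x,r)\times\big(\text{a monomial of degree at least two in }\mathbf v,\ \nabla\mathbf v\text{ and }\psi\text{-factors}\big).
$$
At most one factor is of type $\nabla\mathbf v$. The coefficient $G$ is smooth with bounded derivatives for small $r$. If only $\psi$-factors occur, $G$ is independent of $r$ and decays exponentially in $x$, because it contains a derivative of the profile. The mass component is
$$
-\Big(\psi_tr+\sum_{i\ge2}(\partial_i\psi)\rho w_i\Big)e_1.
$$

\medskip
{\bf Proof of Theorem \ref{stable}.} {\it Existence.} We claim that, on a small ball in $\mathcal X^s$ of pairs with $\psi=\Pi\psi$,
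\begin{equation}\label{quad}
\|\mathcal N(V,\psi)\|_{Y^s}\le C\|Q\|_{L^2\HH^s}\le C\|(V,\psi)\|_{\mathcal X^s}^2,
\end{equation}
together with the corresponding bound for differences. The first inequality holds because $(\mathsf T^{-1})'$ decays exponentially. For the second, note that
\begin{equation}\label{lady}
\|f\|_{L^4}^2\le C\|f\|_{H^s}\|\nabla f\|_{H^s}.
\end{equation}
For $d=2$ this follows from Ladyzhenskaya's inequality. For $d\ge3$ it follows from $\|f^2\|_{L^2}\le\|f\|_{L^d}\|f\|_{L^{2d/(d-2)}}$.

Now $\mathbf v\in L^\infty H^s$ and $\nabla\mathbf v\in L^2H^s$. By \eqref{lady} and the algebra property of $H^{s-1}$ and $H^s$, products of types $\mathbf v\,\mathbf v$ and $\mathbf v\nabla\mathbf v$ lie in $L^2H^s$. Each $\psi$-factor has bounded frequency, so it lies in $(L^2_t\cap L^\infty_t)(H^j_y\cap W^{j,\infty}_y)$ for every $j$. This controls all remaining products, including the mass component in $L^2H^{s+1}$. Additional factors act as bounded multipliers. The same estimates apply to differences, and the claim follows.

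By Proposition \ref{evolution} and \eqref{quad}, solving \eqref{tracked} with $g=\mathcal N(V,\psi)$ defines a contraction on a ball of radius $CE_0$ in $\mathcal X^s$. Its fixed point gives a global solution of \eqref{nsk}. Since $\mathcal V=(r,\rho\bw/(\rho+r))$, we obtain \eqref{mainest}. Since $\psi\in C^1_tH^j_y$ for all $j$, the unshifted solution is in the stated class.

For uniqueness, observe that the difference of two solutions satisfies a linear system with principal part $\mathcal P$, formed with the density of one of them. The coefficients are Lipschitz, and the other terms are bounded from $\HH^1$ to $\HH^0$. The energy inequality \eqref{garding} below and Gronwall's lemma show that the difference vanishes.

{\it Decay of $V$.} We have $\nabla V\in L^2\HH^s$ and, by the equation, $\partial_t\nabla V\in L^2\HH^{s-2}$. Thus $\|\nabla V(t)\|_{s-1}\to0$. Let $\Pi_\epsilon$ be the projection onto $|\xi|\le\epsilon$. It commutes with \eqref{tracked}, so
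$$
\|V(t)\|_{L^2}\le C\big(\|\Pi_\epsilon V_0\|_s+\|\Pi_\epsilon Q\|_{L^2\HH^s}\big)+\epsilon^{-1}\|\nabla V(t)\|_{L^2}.
$$
Let $t\to\infty$ and then $\epsilon\to0$. This gives $\|V(t)\|_s\to0$, and hence $\psi_t\to0$ in $L^2$. Also $\nabla_y\psi\to0$ in $L^2$, because $\nabla_y\psi\in H^1_tL^2_y$.

{\it Decay of $\psi$.} Suppose that $|D_y|^{-\varsigma}\nabla_{t,y}\psi\in L^2L^2$ for some $\varsigma\ge0$. For almost every $\xi$, the function $\hat\psi(\cdot,\xi)$ is in $H^1(0,\infty)$. It therefore tends to zero, and $\sup_t|\hat\psi|^2\le2\|\hat\psi\|_{L^2_t}\|\hat\psi_t\|_{L^2_t}$. Consequently
$$
\int_{|\xi|\le1}|\xi|^{1-2\varsigma}\sup_t|\hat\psi|^2\,d\xi<\infty.
$$
If $d-1>1-2\varsigma$, the Cauchy--Schwarz inequality gives $\sup_t|\hat\psi|\in L^1_\xi$. Dominated convergence then gives $\|\psi(t)\|_{L^\infty}\to0$. For $d\ge3$ we take $\varsigma=0$.

For $d=2$ we show that $\varsigma=1/4$ is admissible. Negative norms are used in a similar way in \cite{GW}. The operator $\mathcal B=|D_y|^{-1/4}$ maps $L^{4/3}(\RR)$ to $L^2(\RR)$, so $\mathcal BV_0\in\HH^1$. Let $(V^i,\psi^i)$ be the Picard iterates starting from zero, and put $N_i=\|\mathcal B(V^i,\psi^i)\|_{\mathcal X^1}$.

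We estimate $Q(V^i,\psi^i)$, and the derivatives entering its $\HH^1$ norm, in $L^2_{t,x}L^{4/3}_y$. If a term has a $\psi$-factor, place that factor in $L^2_tL^4_y$ and the rest in $L^\infty_tL^2_{x,y}$. Otherwise, if some factor of $V^i$ is differentiated, place the factor of highest order in $L^2_{t,x,y}$ and another in $L^\infty_{t,x}L^4_y$. All such terms are $O(E_0^2)$.

The remaining terms are $O(|V^i|^2)$. By \eqref{lady}, they are bounded by $CE_0\|V^i\|_{L^4_{t,x}L^2_y}$. With unmarked norms in $L^2(\RR^2)$, interpolation gives
$$
\|V\|^2\le\|\mathcal BV\|^{3/2}\|\nabla\mathcal BV\|^{1/2}
$$
and
$$
\sup_x\|V(x,\cdot)\|_{L^2_y}^2\le2\|\partial_x\mathcal BV\|\,\|\mathcal B^{-1}V\|\le2\|\mathcal BV\|^{1/2}\|\nabla\mathcal BV\|^{3/2}.
$$
Multiplying these and integrating in time, we find $\|V^i\|_{L^4_{t,x}L^2_y}\le CN_i$. Proposition \ref{evolution} with $j=1$ now yields
$$
N_{i+1}\le C\big(\|\mathcal BV_0\|_1+E_0^2+E_0N_i\big).
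$$
For small $E_0$ the sequence $N_i$ is bounded, and Fatou's lemma completes the proof.
\myqed

\section{Instability of evaporation profiles}\label{evap}

{\bf Proof of Theorem \ref{unstable}.} (i) If $\xi=0$ and $\lambda$ is small, Lemma \ref{reduction}(i) applies. If $k\ge(1+\delta)k_c$, then \eqref{lower} holds with $c_0=\delta|a_0|$. In both cases the proof of Proposition \ref{resolvent} shows that $\lambda-L_\xi$ is invertible.

(ii) Take $\lambda=mk\Lambda'$ with $\Lambda'$ in a fixed compact subset of $(0,\infty)$. Then $\varepsilon=O(m)$, $M$ is comparable to $m^2k^2$, and Lemma \ref{reduction}(ii) applies. The map
$$
(Z,\alpha)\mapsto\big((\lambda-L_\xi)Z-\alpha(0,\rho^{-1}(\rho')^2e_1),\ \ell(Z)\big)
$$
is Fredholm of index zero. It is injective: when $\psi=F=0$, \eqref{reduced} forces $\alpha=0$, and then $V=0$.

Hence \eqref{bordered} has a unique solution with $f=0$ and $\ell(Z)=1$, depending continuously on $\lambda$. The number $\alpha(\lambda)$ is real, because the equivalent system \eqref{system} below has real coefficients. By \eqref{reduced} and \eqref{DD0}, with constants independent of $m$,
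$$
-\frac{\sigma\,\alpha(\lambda)}{m^2k}=R_0(\Lambda')^2+2\Lambda'+a_0+\frac{\sigma_0k}{m^2}+O(m^{1/2}).
$$
The root $\Lambda$ is simple and stays in a compact subset of $(0,\infty)$ determined by $\delta$. Thus $\alpha$ changes sign within $O(m^{1/2})$ of $\Lambda'=\Lambda$. At a zero of $\alpha$, the function $Z$ is an eigenfunction.

(iii) We follow the usual comparison with a growing linear solution, as in \cite{GS}. Let $\gamma_*$ be the supremum of $\Re\lambda$ over the spectra of all the $L_\xi$. By (ii) and Lemma \ref{away}, $0<\gamma_*<\infty$. Choose an eigenvalue $\lambda_0$ of some $L_{\xi_0}$ with $\gamma_0=\Re\lambda_0>2\gamma_*/3$, and let $\Psi$ be its eigenfunction. By (i), $\xi_0\ne0$. By ellipticity, $\Psi$ lies in every $\HH^j$.

Set $\gamma=3\gamma_0/2>\gamma_*$. The resolvent is bounded on $\Re\lambda\ge\gamma$, uniformly in $\xi$. Plancherel's theorem and Lemma \ref{parabolic} show that the solution of $(\partial_t-L)V=g$, $V(0)=0$, satisfies
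\begin{equation}\label{star}
\|V\|_*:=\|e^{\gamma(T-t)}V\|_{L^\infty\HH^s\cap L^2\HH^{s+1}}\le C\|e^{\gamma(T-t)}g\|_{L^2\HH^{s-1}}
\end{equation}
on $(0,T)$, with $C$ independent of $T$.

Fix a real Schwartz function $b(y)$ of unit $L^2$ norm, and put
$$
Z_i=\Psi(x)e^{i\xi_0\cdot y}\,i^{-(d-1)/2}b(y/i),\qquad i=1,2,\dots
$$
(the $i$ in the exponential being the imaginary unit). These functions are bounded in every $\HH^j$, and $(L-\lambda_0)Z_i\to0$ in every $\HH^j$. Given $T$ and a small $c>0$, we may therefore choose the index so large that
$$
V^{\rm lin}=c\,e^{-\gamma_0T}e^{tL}\Re Z_i
$$
satisfies
$$
\|V^{\rm lin}(t)\|_{s+1}\le Cc\,e^{-\gamma_0(T-t)}\quad(0\le t\le T),\qquad \|\nabla_yV^{\rm lin}(T)\|_{L^2}\ge c/C.
$$
The constant $C$ is independent of $T$ and $c$. The lower bound uses $\xi_0\ne0$ and the Riemann--Lebesgue lemma.

Now solve \eqref{nonlinear} with $\psi=0$ and $V=V^{\rm lin}+V'$, $V'(0)=0$. The structure of $Q$ gives $\|\mathcal N(V,0)\|_{s-1}\le C\|V\|_s\|V\|_{s+1}$, with the corresponding bound for differences. Since $2\gamma_0>\gamma$, \eqref{star} shows that the resulting map on $V'$ is bounded by
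$$
C\big(c^2+c\|V'\|_*+\|V'\|_*^2\big).
$$
For small $c$, independent of $T$, it is a contraction on a ball of radius $O(c^2)$. Hence $\|\nabla_yV(T)\|_{L^2}\ge c/(2C)$. The transverse gradient of density and velocity is pointwise comparable to $\nabla_yV$. The initial perturbation is $O(e^{-\gamma_0T})$ in every $\HH^j$, so letting $T\to\infty$ proves (iii).
\myqed

\section{Technical lemmas}\label{tech}

In this section $A\lesssim B$ means $A\le CB$ with $C$ independent of $m,\lambda,\xi$, and $A\approx B$ means $A\lesssim B\lesssim A$.

\subsection{Profiles and energy estimates}

{\bf Proof of Lemma \ref{profiles}.} Define
$$
Nr=p'(\rho)r-\rho r''-\rho''r+\rho'r',
$$
and let $N_0$ be this operator at $\rho=\rho_0$. It is the linearization of \eqref{profile} at $m=0$. It is symmetric with respect to the weight $\rho_0^{-2}$, and its limits $\rho_\pm(W''(\rho_\pm)-\partial_x^2)$ have exponential dichotomies.

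It follows (see \cite{P}) that $N_0$ is Fredholm of index zero from $C^2_b$ to $C_b$, and also from $\omega^{-1}H^2$ to $\omega^{-1}L^2$. Its kernel is spanned by $\rho_0'$, and its range is the annihilator of $\rho_0'/\rho_0^2$. We have
$$
\int\frac{\rho_0'}{\rho_0^2}\,dx=a_0\ne0,\qquad \rho_0'(0)\ne0.
$$
So the implicit function theorem in $C_b^2\times\RR$ gives a solution $(\rho,p_*)$ of \eqref{profile}, smooth in $m$. For large $|x|$ it stays near a saddle point of \eqref{profile}, and so lies on that point's stable or unstable manifold. This gives the uniform exponential convergence. The bounds on higher derivatives follow from the equation.
\myqed

For later use, we note the consequence
\begin{equation}\label{Ncoercive}
\|\omega r\|_{H^2}\lesssim\|\omega N_0r\|_{L^2}\qquad\text{if }\int r\rho_0'\,dx=0.
\end{equation}

{\bf Proof of Lemma \ref{parabolic}.} We use the familiar cross term for Korteweg fluids; compare \cite{DD}. For small $\beta>0$, give $\HH^0$ the equivalent inner product with
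$$
(V,V)_\rho=\int|r|^2+|\nabla r|^2+\rho|\bw|^2+2\beta\Re(\bw\cdot\nabla\bar r).
$$
In $\Re(\mathcal PV,V)_\rho$, the two leading terms that couple $\Delta r$ to $\Div\bw$ cancel. What remains is at most
$$
-\min(\mu,\nu)\|\nabla\bw\|^2-\beta\|\Delta r\|^2+C\beta\|\nabla\bw\|\big(\|\nabla\bw\|+\|\Delta r\|\big)+C\|V\|_1\|V\|_0,
$$
with unmarked norms in $L^2$. Thus, for small $\beta$,
\begin{equation}\label{garding}
\Re(\tilde LV,V)_\rho\le-c\|V\|_1^2+C\|V\|_0^2,\qquad |(\tilde LV,V')_\rho|\lesssim\|V\|_1\|V'\|_1.
\end{equation}
Well-posedness follows in the standard way. Apply \eqref{garding} to the derivatives of $V$ of order at most $j$. The commutators contribute $C\|V\|_j\|V\|_{j+1}$, and the source contributes $C\|g\|_{j-1}\|V\|_{j+1}$. Interpolating $\|V\|_j$ between $\|V\|_{j+1}$ and $\|V\|_{L^2}$ gives the estimate.
\myqed

{\bf Proof of Lemma \ref{absorbing}.} We may take $V$ real. Use the inner product with
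$$
(V,V)_\pm=\int W''(\rho_\pm)r^2+|\nabla r|^2+\rho_\pm|\bw|^2+2\beta\,\bw\cdot\nabla r.
$$
Convection is skew for this product. The cross term also produces $-\beta W''(\rho_\pm)\|\nabla r\|^2$, and there are no variable-coefficient errors. The preceding computation therefore gives
$$
(L_\pm V,V)_\pm\le-c\|\nabla V\|_0^2.
$$
Since $|\omega'|\le\theta\omega$ and $\theta^2\le W''(\rho_\pm)/16$,
$$
(\omega^2V,V)_\pm=(\omega V,\omega V)_\pm-\|\omega'r\|_{L^2}^2\ge c\|\omega V\|_0^2.
$$
Moreover
$$
|(\Div Q+f,V)_\pm|\lesssim\|Q\|_0\|\nabla V\|_0+\|\omega^{-1}f\|_0\|\omega V\|_0.
$$
These inequalities bound $V$ in $L^\infty\HH^0$, and $\nabla V$ and $\omega V$ in $L^2\HH^0$. To finish, apply Lemma \ref{parabolic} to $\omega V$ at level $j$, and then to $\nabla V$ at level $j-1$.
\myqed

{\bf Proof of Lemma \ref{away}.} At spatial frequency $(\xi_1,\xi)$, put $\varkappa=\xi_1^2+k^2$. The eigenvalues of the symbol of $L_\pm$ are $-iu_\pm\xi_1+z$, where $z=-\mu\varkappa/\rho_\pm$ or
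\begin{equation}\label{symbol}
z^2+\frac{\nu\varkappa}{\rho_\pm}z+\varkappa\big(p'(\rho_\pm)+\rho_\pm\varkappa\big)=0.
\end{equation}
They have negative real part unless $\varkappa=0$, in which case they vanish. So the limiting operators are invertible for $\Re\lambda\ge0$, $h>0$. Patching their inverses shows that $\lambda-L_\xi$ is Fredholm there.

Let $f=(\lambda-L_\xi)Z$. Real and imaginary parts in \eqref{garding} give
$$
|\lambda|\|Z\|_0^2+\|Z\|_1^2\lesssim\|Z\|_0^2+\|f\|_0\|Z\|_0.
$$
Applied to first derivatives, \eqref{garding} also gives $\|Z\|_2\lesssim\|L_\xi Z\|_0+\|Z\|_0$. For large $h$, these inequalities and the Lax--Milgram theorem prove invertibility and the stated bound. By connectedness the index is zero throughout.

Next let $m=0$, and suppose that $(r,\bw)$ is in the kernel, with $\Re\lambda\ge0$ and $h>0$. The operator $\mathsf M=W''(\rho_0)-\partial_x^2$ is nonnegative, since it annihilates $\rho_0'$, which has no zero. The energy identity gives
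$$
\Re\lambda\int\big(\rho_0|\bw|^2+\bar r(\mathsf M+k^2)r\big)+\min(\mu,\nu)\int\big(|\bw'|^2+k^2|\bw|^2\big)\le0.
$$
Hence $\bw=0$. The equations then give $\lambda r=0$ and $(\mathsf M+k^2)r=0$, so $r=0$. By compactness, the bound holds at $m=0$ on all of $\{\Re\lambda\ge0,\ h\ge h_0\}$. Finally, $L_\xi$ differs from its value at $m=0$ by $O(m)$ as a map $\HH^2\to\HH^0$, uniformly in $\xi$. A Neumann series completes the proof.
\myqed

\subsection{The reduced symbol}

{\bf Proof of Lemma \ref{dispersion}.} The numbers $S_\pm$ lie in the sector $|\arg|\le\pi/4$, and $|S_\pm|\approx\tau$. Both terms in
$$
\Gamma=\big(S_+^{-1}+S_-^{-1}\big)^{-1}+\frac{m^2}{S_++S_-}
$$
lie in the same sector. Thus $\Re\Gamma\approx|\Gamma|\approx\tau$. Also
$$
\Gamma-m=\frac{(S_+-m)(S_--m)}{S_++S_-}=O(|\lambda|^{1/2}+k).
$$
Young's inequality gives
\begin{equation}\label{young}
kn(|\lambda|^{1/2}+k)\lesssim k^{1/4}M,\qquad kn\tau\lesssim M.
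\end{equation}
Since $\DD-\DD_0=k(\Gamma-m)(2\lambda+mak)$, this proves \eqref{DD0}. For \eqref{lower}, fix a large constant $C_0$ and consider two cases.

{\it Case $|\lambda|\ge C_0mk$.} Here $n\approx|\lambda|$. As $\lambda$ and $1/\lambda$ have positive real part,
$$
\Re(\DD/\lambda)\ge2k\Re\Gamma-m|a|k^2|\Gamma|/|\lambda|\gtrsim k\tau.
$$
Hence $|\DD|\gtrsim kn\tau$. On the other hand,
$$
|\DD-R\lambda^2-\sigma k^3|\lesssim(C_0^{-1}+k^{1/4})M.
$$
If $R|\lambda|^2/(\sigma k^3)\notin[1/2,2]$, the last bound gives $|\DD|\gtrsim M$. Otherwise $n\approx k^{3/2}$ and $M\approx k^3$, so the first bound gives $|\DD|\gtrsim\tau k^{-1/2}M$. In this range $\tau\gtrsim k^{3/4}$ and $\varepsilon\approx k^{1/2}+\tau$. Therefore
$$
\tau k^{-1/2}\gtrsim k^{1/4}+\tau^{1/2}\gtrsim\varepsilon^{1/2}.
$$

{\it Case $|\lambda|\le C_0mk$.} Write $\lambda=mk\Lambda'$. Then
$$
\DD_0=m^2k^2\big(R(\Lambda')^2+2\Lambda'+b_*\big),\qquad b_*=a+\sigma k/m^2.
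$$
With constants depending on $c_0$ and $C_0$, the hypothesis gives $b_*\approx1+k/m^2$ and $M\approx m^2k^2b_*$. A quadratic with positive coefficients has no root in the closed right half-plane. By compactness for bounded $b_*$, and directly for large $b_*$, we get $|\DD_0|\gtrsim M$. By \eqref{DD0}, $|\DD|\gtrsim M$.
\myqed

\subsection{The low-frequency reduction}

{\bf Proof of Lemma \ref{reduction}.} Throughout, $\tau$ is small. Note that $m+h\lesssim\tau$ and $n\le h$.

\medskip
{\it Step 1. Flux variables.} By rotation and reflection in $y$, assume that $\xi=(k,0,\dots,0)$. The components $w_j$ with $j\ge3$ decouple and satisfy
$$
\rho\lambda w_j+mw_j'-\mu(w_j''-k^2w_j)=\rho f^j.
$$
Choose a bounded positive function $\varpi$ with $\varpi'=-\sech(\varsigma x)$, where $\varsigma=\min(\theta,m/(2\mu))$. Then $-m\varpi'-\mu\varpi''\ge m\omega^2/2$. Multiplying by $\varpi\bar w_j$ and taking real parts gives $\|\omega w_j\|_{L^2}\le C_mF$.

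For the other components of $V$, write $w=w_1$ and $v=iw_2$. Introduce the mass flux, normal stress and vorticity
\begin{equation}\label{fluxes}
\begin{aligned}
J&=\rho(w+\lambda\psi)+ur,\\
q&=Nr+k^2\rho(r+\psi\rho')-\nu(w'+kv),\\
\Omega&=v'+kw+k\psi u'.
\end{aligned}
\end{equation}
Then \eqref{bordered} becomes
\begin{equation}\label{system}
\begin{aligned}
J'&=-\lambda r-k\rho v+f_0,\\
q'&=-\rho\lambda w-mw'-u'J-\mu k\Omega+k^2\rho'r+(k^2\psi+\alpha)(\rho')^2+f_1,\\
v'&=\Omega-kw-k\psi u',\\
\mu\Omega'&=m\Omega+\rho\lambda v-mkw-k(q+\rho''r-\rho'r')-f_2,
\end{aligned}
\end{equation}
where $(f_0,f_1,f_2)=(f^0,\rho f^1,i\rho f^2)$ in terms of the components of $f$.

To check this, let $\Theta_Z=w'+kv+\psi u''$ be the divergence of the velocity of $Z$. The first component of the viscous term is $\nu\Theta_Z'-\mu k\Omega$, and $i$ times the second is $\mu\Omega'-\nu k\Theta_Z$. Now use $L\Phi=0$ and the identities
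$$
\rho(uu'+g')=\nu u'',\qquad \rho'(W''(\rho)r-r'')=(\rho''r-\rho'r')'+g'r,
$$
where $g=W'(\rho)-\rho''$.

Eliminating $w$ from the definition of $q$, we also obtain
\begin{equation}\label{density}
N_0r=q+\nu(J/\rho)'+\nu kv-k^2\psi\rho\rho'+O\big((m+k^2)(|r|+|r'|+|r''|)\big).
\end{equation}

\medskip
{\it Step 2. Outer solutions.} Put $\langle g\rangle_j=\|e^{\theta|x|}g\|_{H^j(\RR\setminus\{0\})}$. On $\pm x>0$, equations \eqref{fluxes}--\eqref{system} form a first-order system
$$
Y'=\mathbb A_\pm Y+G,\qquad Y=(J-\rho_\pm\lambda\psi,\ q,\ v,\ \Omega,\ r,\ r')\in L^2,
$$
with constant $\mathbb A_\pm$ and $\langle G\rangle_0<\infty$. At $m=\lambda=k=0$, the eigenvalues of $\mathbb A_\pm$ are $0$, with multiplicity four, and the two square roots of $W''(\rho_\pm)$. So for small $\tau$ there are four {\it slow} eigenvalues, of modulus less than $\theta/2$. The other two have real parts exceeding $2\theta$ in modulus.

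By variation of constants, $Y=Y^\pm+\tilde Y$ on $\pm x>0$. Here $\langle\tilde Y\rangle_1<\infty$, and $Y^\pm$ is a square-integrable solution of the homogeneous system that lies in the slow subspace.

For each unknown we write $g=g^\pm+\tilde g$ accordingly, with $J^\pm=\rho_\pm(w^\pm+\lambda\psi)+u_\pm r^\pm$. We set
$$
g_\pm=g^\pm(0),\qquad [g]=g_+-g_-.
$$
With $D=\lambda+u_\pm\partial_x$, and with superscripts omitted, the outer solutions satisfy
\begin{equation}\label{outer}
\begin{gathered}
Dr+\rho_\pm\Theta=0,\qquad \rho_\pm Dw+q'+\mu k\Omega=0,\qquad \rho_\pm Dv-kq-\mu\Omega'=0,\\
\Theta:=w'+kv,\qquad \Omega=v'+kw,\\
q=\big(p'(\rho_\pm)+\rho_\pm(k^2-\partial_x^2)\big)r-\nu\Theta.
\end{gathered}
\end{equation}

Taking the curl gives $\rho_\pm D\Omega=\mu(\Omega''-k^2\Omega)$. Hence
$$
\Omega^\pm=\Omega_\pm e^{\mp(z_\pm-k)x},\qquad z_\pm=\frac{S_\pm\mp m}{2\mu},\qquad \Re z_\pm>k,
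$$
and
\begin{equation}\label{z}
|z_+|\lesssim\tau,\qquad |z_-|\approx|z_++z_-|\approx\tau.
\end{equation}

Taking the divergence gives $q''-k^2q=D^2r$. This is an equation for $r$ with characteristic equation
$$
(z^2-k^2)\Big(p'(\rho_\pm)+\rho_\pm(k^2-z^2)+\frac\nu{\rho_\pm}(\lambda+u_\pm z)\Big)=(\lambda+u_\pm z)^2.
$$
By \eqref{symbol} it has no imaginary root, and it is even in $z$ when $u_\pm$ is set to zero. It therefore has two roots in each open half-plane, of which exactly one is slow.

Thus $r^\pm$, $q^\pm$ and $\Theta^\pm$ are multiples of $e^{\mp\zeta_\pm x}$, where $\Re\zeta_\pm>0$ and $|\zeta_\pm^2-k^2|\approx|\lambda\mp u_\pm\zeta_\pm|^2$. This relation gives $|\zeta_\pm|+k\approx h$ and $|\lambda\mp u_\pm\zeta_\pm|\lesssim n$. Consequently
\begin{equation}\label{zeta}
|\zeta_\pm+k|\approx h,\qquad |\zeta_\pm-k|\lesssim n^2/h,\qquad |r_\pm|\approx|q_\pm|,\qquad |\Theta_\pm|\lesssim n|q_\pm|.
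\end{equation}

On $\pm x>0$, integrate $(v\mp w)'=\pm k(v\mp w)+\Omega\mp\Theta$ from $\pm\infty$. Also evaluate the second equation of \eqref{outer} at $x=0$. We obtain the exact relations
\begin{gather}
v_\pm\mp w_\pm=\mp\frac{\Omega_\pm}{z_\pm}+\frac{\Theta_\pm}{\zeta_\pm+k},\label{F1}\\
\rho_\pm\lambda w_\pm+m(\Theta_\pm-kv_\pm)\mp\zeta_\pm q_\pm+\mu k\Omega_\pm=0.\label{F2}
\end{gather}

We measure the solution by two numbers:
\begin{align*}
A&=\sum_\pm(|v_\pm|+|w_\pm|+|q_\pm|)+(n+k^2)|\psi|+|\alpha|,\\
P&=\sum_\pm(|q_\pm|+|J_\pm|)+k^2|\psi|+|\alpha|+hA.
\end{align*}
Then $P\lesssim A$, and \eqref{F1} gives $|\Omega_\pm|\lesssim\tau A$. On $\pm x>0$, the outer equations imply
\begin{equation}\label{growth}
\begin{gathered}
|r^\pm|+|q^\pm|\lesssim P,\qquad |v^\pm|+|w^\pm|\lesssim Ae^{\theta|x|/2},\\
|J^\pm-J_\pm|+|(J^\pm)'|\lesssim hAe^{\theta|x|/2}.
\end{gathered}
\end{equation}
Each derivative of $r^\pm$ or $q^\pm$ gains a factor $O(h)$.

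We also need the sign of the acoustic energy flux. Multiply the two momentum equations in \eqref{outer} by $\bar w$ and $\bar v$, integrate over $\pm x>0$, and take real parts. Use $\Theta=-Dr/\rho_\pm$ in the elastic part of $q$. The interior terms add up to the integral of
$$
\Re\lambda\big(\rho_\pm|w|^2+\rho_\pm|v|^2+(W''(\rho_\pm)+k^2)|r|^2+|r'|^2\big)+\nu|\Theta|^2+\mu|\Omega|^2,
$$
which is nonnegative. Apart from $\mp\Re(q_\pm\bar w_\pm)$, the boundary terms are $O((m+|\lambda|)A^2+|\Omega_\pm|A)$. Hence
\begin{equation}\label{F3}
\pm\Re(q_\pm\bar w_\pm)\ge-C\tau A^2.
\end{equation}

\medskip
{\it Step 3. Jump conditions.} Put $\check v=\tilde v+k\psi(u-u_\pm)$ on $\pm x>0$, so that $\langle\tilde v-\check v\rangle_0\lesssim mk|\psi|\le A$. Define
\begin{align*}
\mathcal E_1&=\|\omega r\|_{H^2}+\langle\tilde r\rangle_2+\langle\tilde w\rangle_1,\\
\mathcal E_2&=\langle\tilde J\rangle_1+\langle\tilde q\rangle_1+\langle\tilde\Omega\rangle_1+\langle\check v\rangle_1.
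\end{align*}
Since $\ell(V)=0$, the bounds \eqref{Ncoercive}, \eqref{density} and \eqref{growth} give $\|\omega r\|_{H^2}\lesssim P+\mathcal E_2$.

Next subtract the outer equation for $r^\pm$ from the equation for $r$. The function $\rho_\pm(W''(\rho_\pm)-\partial_x^2)\tilde r$ equals $\tilde q+\nu(\tilde J/\rho)'+\nu k\tilde v$, plus terms of size
$$
(m+k^2)(|\tilde r|+|\tilde r'|)+e^{-\theta_0|x|}\big(|r|+|r'|+|r''|+|J^\pm|+|(J^\pm)'|+k^2|\psi|\big).
$$
Its boundary values are $\tilde r(0\pm)=r(0)-r_\pm$. The weighted Dirichlet estimate on each half-line bounds $\langle\tilde r\rangle_2$. The formula $w=(J-ur)/\rho-\lambda\psi$ then bounds $\langle\tilde w\rangle_1$. We conclude that
\begin{equation}\label{E1}
\mathcal E_1\lesssim P+\mathcal E_2.
\end{equation}

Subtracting the outer equations from \eqref{system}, and using $u'=O(me^{-\theta_0|x|})$, we find
\begin{equation}\label{excess}
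\begin{aligned}
\langle\tilde J'\rangle_0&\lesssim h(\mathcal E_1+\mathcal E_2+A)+F,\\
\langle\tilde q'-(k^2\psi+\alpha)(\rho')^2\rangle_0&\lesssim\tau(\mathcal E_1+\mathcal E_2+P)+|\lambda|A+F,\\
\langle\tilde\Omega'\rangle_0&\lesssim m\langle\tilde\Omega\rangle_0+h(\mathcal E_1+\mathcal E_2)+|\lambda|A+F,\\
\langle\check v'\rangle_0&\lesssim\langle\tilde\Omega\rangle_0+k\mathcal E_1.
\end{aligned}
\end{equation}
Integration from infinity gives $\langle g\rangle_1\lesssim\langle g'\rangle_0$ whenever $\langle g\rangle_0<\infty$. Use this in \eqref{excess}, substituting the third line into the fourth. We get $\mathcal E_2\lesssim P+F+\tau(\mathcal E_1+\mathcal E_2)$. With \eqref{E1}, this gives
\begin{equation}\label{inner}
\mathcal E_1+\mathcal E_2\lesssim P+F,\qquad \|\omega(r,w,v)\|_{L^2}\lesssim A+F.
\end{equation}

The functions $J,q,v,\Omega$ are continuous at $0$, so for each of them $[g]=\int_{\RR\setminus\{0\}}\tilde g'\,dx$. Insert \eqref{inner} into \eqref{excess}, and use $P\lesssim A$ and $u_--u_+=ma$. The result is
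\begin{equation}\label{jumps}
\begin{aligned}
|[J]|&\lesssim hA+F,\\
\big|[q]-\sigma(k^2\psi+\alpha)\big|&\lesssim|\lambda|A+\tau P+F,\\
|[\Omega]|+\big|[v]-mak\psi\big|&\lesssim|\lambda|A+kP+F.
\end{aligned}
\end{equation}
The same estimates, with \eqref{growth}, show that
$$
\|\omega(q-q_-)\|_{L^2}+\|\omega(J-J_-)\|_{H^1}\lesssim k^2|\psi|+|\alpha|+hA+\tau P+F.
$$
Now integrate \eqref{density} against $\rho_0'/\rho_0^2$, which annihilates the left side. With $K=\int(\rho_0')^2\rho_0^{-4}dx>0$, we obtain the linearized kinetic relation
\begin{equation}\label{kinetic}
|a_0q_--\nu KJ_-|\lesssim k^2|\psi|+|\alpha|+hA+\tau P+F.
\end{equation}
In particular, after absorbing $\tau P$,
\begin{equation}\label{Pbound}
P\lesssim\sum_\pm|q_\pm|+k^2|\psi|+|\alpha|+hA+F.
\end{equation}

\medskip
{\it Step 4. Velocities.} Let $e=\tau A+P+F/\tau$. The definition of $J$ gives
\begin{equation}\label{w}
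w_\pm=-\lambda\psi+O(P).
\end{equation}
Since $|\lambda|\le\tau^2$ and $k\le\tau$, the last line of \eqref{jumps} is $O(\tau e)$. By \eqref{z}, $\Omega_-/z_-=\Omega_+/z_-+O(e)$. Notice that the error is divided only by $z_-$, and never by the possibly much smaller $z_+$. Thus \eqref{F1} becomes
$$
v_+=-\lambda\psi-\frac{\Omega_+}{z_+}+O(e),\qquad v_-=\lambda\psi+\frac{\Omega_+}{z_-}+O(e).
$$
Subtract these and use the jump condition for $v$ to get
$$
\Omega_+=-\frac{z_+z_-}{z_++z_-}\big((2\lambda+mak)\psi+O(e)\big).
$$
By \eqref{z}, it follows that $|v_\pm|\lesssim n|\psi|+e$. Direct substitution of $z_\pm$ shows that
$$
\frac{m(z_--z_+)+2\mu z_+z_-}{z_++z_-}=\Gamma.
$$
Therefore
\begin{equation}\label{shear}
m(v_++v_-)-\mu(\Omega_++\Omega_-)=\Gamma(2\lambda+mak)\psi+O(\tau e).
\end{equation}
Combining the bounds on $v_\pm$ and $w_\pm$ with \eqref{Pbound}, and absorbing $\tau A$, we also have
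\begin{equation}\label{Abound}
A\lesssim(n+k^2)|\psi|+|\alpha|+\sum_\pm|q_\pm|+F/\tau.
\end{equation}

\medskip
{\it Step 5. Proof of (i).} In this step only, constants depend on $\eta$. Take $m\le\eta/2$. Then $|\lambda|\approx n\approx h$ and $k^2|\psi|\lesssim\tau A$. By \eqref{jumps} and \eqref{kinetic}, the quantities $[q]$, $[J]$ and $a_0q_--\nu KJ_-$ are all $O(\tau A+F)$. Since $w_\pm=J_\pm/\rho_\pm-\lambda\psi+O(mA)$,
$$
[w]=-\frac{a_0^2}{\nu K}\,q_-+O(\tau A+F).
$$
Adding the two inequalities \eqref{F3} gives
$$
\Re\big(q_-\overline{[w]}+[q]\bar w_+\big)\ge-C\tau A^2.
$$
Hence $|q_-|^2\lesssim\tau A^2+FA$, and so
$$
|q_\pm|\lesssim\tau^{1/2}A+F/\tau.
$$
Dividing \eqref{F2} by $\lambda$ gives the same bound for $w_\pm$. By \eqref{Pbound} and \eqref{w}, it also holds for $\lambda\psi$. Now \eqref{Abound} gives $A\lesssim\tau^{1/2}A+F/\tau$, that is, $A\lesssim F/\tau\le F/m$. Together with \eqref{inner} and Step 1, this proves (i).

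\medskip
{\it Step 6. Proof of (ii).} Take $\eta_0$ small. Then $h\approx k$, $\varepsilon$ is small, and $|\zeta_\pm|\ge k/2$ by \eqref{zeta}. Equation \eqref{F2} gives $k|q_\pm|\lesssim(n+k\tau)A$, that is, $|q_\pm|\lesssim\varepsilon A$. By \eqref{Abound},
\begin{equation}\label{Afinal}
A\lesssim(n+k^2)|\psi|+|\alpha|+F/\tau.
\end{equation}
With \eqref{inner} and Step 1, this is the first assertion of (ii). Next, \eqref{Pbound}, \eqref{Afinal} and \eqref{young} give
\begin{equation}\label{Pfinal}
kP+k\tau A\lesssim M|\psi|+k|\alpha|+kF/\tau,
\end{equation}
because $(n+k\tau)(n+k^2)+k^3\lesssim M$.

Finally, add the two equations \eqref{F2}. By \eqref{w}, \eqref{zeta} and \eqref{shear},
$$
R\lambda^2\psi+k\Gamma(2\lambda+mak)\psi+k[q]=O(nP+k\tau e).
$$
Insert the jump condition for $q$ from \eqref{jumps}. Since $k|\lambda|A\le nP$, we obtain
$$
|\DD\psi+\sigma k\alpha|\lesssim(n+k\tau)P+k\tau^2A+kF\lesssim\varepsilon(kP+k\tau A)+kF.
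$$
By \eqref{Pfinal} and $\tau\ge m$, this is \eqref{reduced}.
\myqed

\end{document}
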